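\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ep}{\epsilon}
\newcommand{\reg}{X'_{\rm reg}}

\begin{document}

\title[Tangent flows of ancient K\"ahler-Ricci flows]{Uniqueness of smooth tangent flows at infinity of ancient K\"ahler-Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the backward limits of noncollapsed ancient K\"ahler-Ricci flows on complete manifolds. We prove that the tangent flow at infinity is unique when all such tangent flows are smooth. For a singularity model of a compact flow, it is enough that one of them is smooth. As an application, every $\kappa$-noncollapsed Type I ancient K\"ahler-Ricci flow has a unique asymptotic shrinker. We assume no polarization, and nothing about the curvature, the ends or the deformations of the shrinker. In the K\"ahler case, this extends the theorems of Chan-Ma-Zhang for closed shrinkers and of Fang-Li for cylinders.
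\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $(M^n,J,\omega_t)_{t\le0}$ be a complete ancient solution of the K\"ahler-Ricci (KR) flow,
\begin{align}\label{flow}
\frac{\partial\omega_t}{\partial t}=-{\rm Ric}(\omega_t),
\end{align}
with bounded curvature on each compact time interval. Let $\nu_t$ be the conjugate heat kernel measure based at a point of $M\times\{0\}$. We call the solution \emph{noncollapsed} if the Nash entropy of $\nu_t$ is bounded below. By Bamler's theory \cite{Ba1,Ba2,Ba3}, the rescaled flows
\begin{align}\label{rescale}
(M,J,\tau^{-1}\omega_{\tau t},\nu_{\tau t})
\end{align}
then subconverge, along any sequence $\tau_i\to\infty$, to a shrinking KR soliton with singularities of codimension at least $4$. Such a limit is a \emph{tangent flow at infinity}. A basic question is the following.

\smallskip
{\it Is the tangent flow at infinity independent of the sequence $\tau_i$?}
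\smallskip

The question is raised for Ricci flows in \cite{CMZ1}. For KR flows, a positive answer is predicted by Sun-Zhang \cite{SZ}. Chan-Ma-Zhang \cite{CMZ1} gave a positive answer when one tangent flow is a closed smooth shrinker, using the \L ojasiewicz inequality of Sun-Wang \cite{SW}. For noncompact shrinkers, the results known to us depend on the shape of the end. After work of Colding-Minicozzi \cite{CM}, cylinders were treated by Fang-Li \cite{FL} and a class of generalized cylinders by Li \cite{Li}. Asymptotically conical tangent flows are studied by Li-Yan-Zhang \cite{LYZ} and by Chen-Hallgren-Lavoyer \cite{CHL}.

There is also an algebraic method, due to Donaldson-Sun \cite{DS} for polarized K\"ahler-Einstein limits and to Chen-Sun-Wang \cite{CSW} for the flow on a Fano manifold. It starts from global holomorphic sections. These are not given for an ancient solution, since $M$ is not assumed to be algebraic and $[\omega_t]$ need not be proportional to $c_1(M)$. In this paper, we prove

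\begin{theo}\label{main}
Let $(M,J,\omega_t)$ be a noncollapsed ancient solution of (\ref{flow}). Suppose that one of the following holds:

(a) every tangent flow at infinity is smooth;

(b) one tangent flow at infinity is smooth, and the solution is a blow-up limit at a finite time singularity of a KR flow on a compact manifold.

\noindent Then the flows (\ref{rescale}) converge smoothly in the Cheeger-Gromov sense to a single shrinker as $\tau\to\infty$. In particular, all tangent flows at infinity are holomorphically isometric.
\end{theo}

The shrinker in Theorem \ref{main} is arbitrary. It may be the soliton of Bamler-Cifarelli-Conlon-Deruelle \cite{BCCD}, or the product of $\C^k$ with any compact KR soliton, whatever its deformations are. Naber \cite{Na} showed that a $\kappa$-noncollapsed Type I ancient flow has asymptotic shrinkers along subsequences. As an application of Theorem \ref{main}, we remove the subsequences.

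\begin{cor}\label{typeI}
Let $(M,J,\omega_t)$ be $\kappa$-noncollapsed, with $|{\rm Rm}|\le C/|t|$. Then its asymptotic shrinker is unique up to holomorphic isometry.
\end{cor}

We do not treat flows all of whose tangent flows at infinity are singular. Conditions (a) and (b) are used only to ensure that the soliton vector field of each tangent flow is complete on the regular part. Thus one smooth tangent flow is enough whenever this completeness holds (cf. Theorem \ref{general}).

The idea is to work only during the time in which the flow stays near a smooth tangent flow $X$. On that time interval we construct almost holomorphic sections of $K_M^{-m}$ by a homotopy argument, of the kind used in proofs of Grauert's direct image theorem \cite{FK}. Their multiplication table moves in one orbit of a reductive group, up to a summable error. Hence the invariants of a Luna slice are almost conserved. It follows that a shrinker at which the flow leaves a neighborhood of $X$ must degenerate to $X$, and then it equals $X$ by K-polystability. The combination of the slice theorem with polystability comes from \cite{Do,DS,CSW}. We use an elementary slice as in Wang-Zhu \cite[Lemma 3.1]{WZ}.

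The sections are arranged in the following way.

In Section 1, we recall the facts that we need on shrinkers and tangent flows.

In Section 2, we construct the almost holomorphic sections (cf. Proposition \ref{spectral}).

In Section 3, we prove the conservation of the slice invariants (cf. Proposition \ref{conserved}).

In Section 4, we show that a tangent flow near $X$ is smooth, and that it is isomorphic to $X$ if its invariants vanish (cf. Proposition \ref{gap}).

In Section 5, we prove Theorem \ref{main} and Corollary \ref{typeI}.

In Section 6 (an appendix), we prove the known rigidity properties of shrinkers in the form used here (cf. Theorem \ref{rigid}).

\section{Shrinkers and tangent flows}

\subsection{Smooth shrinkers}
A \emph{smooth shrinker} is a complete K\"ahler manifold $(X,J,\omega)$ with a function $f$ such that $\nabla f$ is real holomorphic and
\begin{align}\label{soliton}
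{\rm Ric}(\omega)+\ii\partial\db f=\omega.
\end{align}
Set $Z=\frac12\nabla f$, $\xi=J\nabla f$ and $\Delta_f=\frac12\Delta_g-Z$. We normalize $f$ by $\Delta_ff=-f$. Since the scalar curvature is nonnegative,
\begin{align}\label{Zf}
0\le Z(f)\le f+n.
\end{align}
The function $f$ grows like the square of the distance, and the volume growth is at most Euclidean \cite{CZ}. Let $\sigma_s$ be the flow of $Z$ and $\nu$ the probability measure proportional to $e^{-f}\omega^n$. The associated KR flow and conjugate heat flow are
$$\omega^X_t=|t|\,\sigma_{-\log|t|}^*\omega,\qquad \nu^X_t=\sigma_{-\log|t|}^*\nu.$$
Let $\db^*$ be the adjoint of $\db$ in $L^2(\nu)$ and $\Box$ the corresponding Laplacian. On functions, $\Box=-\Delta_f+\frac{\ii}{2}\xi$. For compactly supported $(0,1)$-forms, the Bochner-Kodaira formula reads
\begin{align}\label{BK}
\|\db\alpha\|^2+\|\db^*\alpha\|^2=\|\nabla^{0,1}\alpha\|^2+\|\alpha\|^2.
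\end{align}

Let $\K$ be the identity component of the compact group of holomorphic isometries preserving $f$, and $\T\subset\K$ the torus generated by $\xi$. A holomorphic section $s$ of $K_X^{-m}$ is \emph{homogeneous of weight $w$} if $\sigma_r^*s=e^{wr/2}s$. Denote the space of these sections by $R_\gamma$, where $\gamma=(m,w)$, and put
$$R=R(X)=\bigoplus_{m\ge0,\,w}R_{(m,w)}.$$
By Sun-Zhang \cite[Theorem 3.1]{SZ}, $X$ is a polarized Fano fibration. That is, there is a $\T$-equivariant projective morphism $\pi:X\to Y$ onto a normal affine variety, with $\pi_*\mathcal O_X=\mathcal O_Y$ and $-K_X$ relatively ample, and nonconstant homogeneous functions on $Y$ have positive weight. Hence $R$ is a finitely generated normal domain of dimension $n+1$, and $X={\rm Proj}\,R$ for the grading by $m$. We fix $c>0$ such that $\deg\gamma=w+cm$ is positive for all $\gamma\neq0$ with $R_\gamma\ne0$. Objects on a second shrinker $X'$ carry a prime.

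\begin{theo}\label{rigid}
Let $X$ and $X'$ be smooth shrinkers.

(1) The automorphism group of the bigraded ring $R(X)$ is reductive.

(2) Let $\mathcal X$ be a variety which is projective over an affine variety, and $\tau:\mathcal X\to\C$ a smooth morphism. Suppose that $\C^*\times\T\times\K'$ acts algebraically on $\mathcal X$, where $\C^*$ covers the standard action on $\C$ and $\T\times\K'$ preserves the fibers. Suppose that $\mathcal X_0=X$ as a $\T$-variety and $\mathcal X_1=X'$ as a $\K'$-variety. Then there is a holomorphic isometry $X'\to X$ which matches the potentials.
\end{theo}

Theorem \ref{rigid} is a combination of volume minimization \cite{SZ} with the Matsushima, uniqueness and K-polystability theorems of Esparza-Zhang \cite{EZ} (see also \cite{CD}). We claim no novelty for it. Since $\xi$ and $\xi'$ are not assumed to agree in (2), we include a proof in Section 6.

\subsection{Tangent flows}
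Let $X'$ be a tangent flow at infinity, identified with its time $-1$ slice. We use the following results of \cite[Sections 3 and 9]{Ba1} and \cite[Sections 2 and 15]{Ba2}, which hold for complete flows with bounded curvature by \cite[Appendix]{Ba3}.

\smallskip
(B1) $X'$ is the metric completion of a connected K\"ahler manifold $\reg$, on which (\ref{soliton}) and (\ref{Zf}) hold. The measure $\nu'$ has finite second moment. The complex structures, metrics and conjugate heat kernels converge smoothly on the regular part of the space-time.

(B2) Space-time regions of the rescaled flows on which the geometry is uniformly bounded and the conjugate heat kernel is uniformly positive subconverge to regions in the regular part.

(B3) The singular set has Minkowski codimension at least $4$. Thus there are $\zeta_k\in C_c^\infty(\reg)$ with $0\le\zeta_k\le1$, $\zeta_k\to1$ and $\int|\nabla\zeta_k|^2(1+d^2)\,d\nu'\to0$. Here $d$ is the distance to a fixed point.

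(B4) In self-similar variables, the heat flow is a Markov semigroup $Q_s$ preserving $\nu'$. If $u$ is bounded and Lipschitz, then $Q_su$ is uniformly Lipschitz, tends to $u$ as $s\to0$, and solves $\partial_s=\Delta_{f'}$ on $\reg$. If $\mathsf N$ is the Gaussian distribution function, then $\mathsf N^{-1}(Q_1\mathbf 1_S)$ is Lipschitz with a universal constant, for every Borel set $S$ with $0<\nu'(S)<1$.
\smallskip

By the last property, $Q_1\mathbf 1_S(x)\le C_B(Q_1\mathbf 1_S(x'))^{3/4}$ for $x,x'$ in a ball $B$. Averaging over $x'$ gives $Q_1\mathbf 1_S\le C_B\nu'(S)^{3/4}$ on $B$. Applying this to the level sets of $|u|$, we get
\begin{align}\label{sup}
\sup_B|Q_1u|\le C_B\|u\|_{L^2(\nu')}.
\end{align}

We say that $X'$ satisfies (H) if $\nabla f'$ is complete on $\reg$. In this case the regular part of the space-time is $\reg\times(-\infty,0)$, with the flow $(\omega_t^{X'},\nu^{X'}_t)$.

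\section{Almost holomorphic sections}

In this section and the next three, $X$ is a fixed smooth shrinker. We write $\delta(\ep)$ for any quantity which tends to $0$ with $\ep$ and otherwise depends only on $X$ and the choices made below. The number $\ep$ is always assumed to be small.

Choose $D$ such that $R$ has generators and relations of degree at most $D$. Set
$$\Gamma=\{\gamma\,|~R_\gamma\neq0,~0<\deg\gamma\le D\},\qquad E=\bigoplus_{\gamma\in\Gamma}R_\gamma.$$
Let $h_1,\dots,h_r$ be a homogeneous basis of the functions in $E$, and let $U=\{\sum|h_i|^2<1\}$. This is a relatively compact, weakly pseudoconvex, $\T$-invariant domain. Its boundary is smooth, and $Z$ points outward along it. If $X$ is compact, then $U=X$. Fix a domain $U_1$ with $\sigma_{-1}(\bar U)\subset U_1\Subset U$.

\begin{defi}
An \emph{$\ep$-chart at scale $j\in\mathbb Z$} is an embedding $\Phi:\{f\le\ep^{-1}\}\to M$ such that $\Phi^*(J,e^{-j}\omega_{e^jt},\nu_{e^jt})$ differs from $(J,\omega^X_t,\nu^X_t)$ by less than $\ep$ in $C^{[1/\ep]}$, for $t\in[-4,-\frac14]$. Charts in a tangent flow satisfying (H) are defined in the same way, with $j=0$.
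\end{defi}

\begin{lem}\label{transition}
Let $\Phi_j$ and $\Phi_{j+1}$ be $3\ep$-charts at scales $j$ and $j+1$. After composing $\Phi_j$ with a holomorphic isometry of $X$ preserving $f$, the map $\kappa_j=\Phi_{j+1}^{-1}\Phi_j$ is $\delta(\ep)$-close to $\sigma_{-1}$ in $C^{n+5}(\bar U)$.
\end{lem}

\begin{proof}
Both $\Phi_j\sigma_1$ and $\Phi_{j+1}$ pull $(J,e^{-j-1}\omega_{-e^{j+1}},\nu_{-e^{j+1}})$ back to a structure close to $(J,\omega,\nu)$. The two images of a fixed compact set of $\nu$-measure at least $2/3$ must intersect. Thus, along any sequence with $\ep\to0$, the maps $\Phi_{j+1}^{-1}\Phi_j\sigma_1$ subconverge to a holomorphic isometry preserving $f$. Such an isometry commutes with $\sigma_s$, and the lemma follows.
\end{proof}

A \emph{chain} is a sequence of $3\ep$-charts $\Phi_j$ at scales $j_0\le j\le N$ whose transitions $\kappa_j$ are as in Lemma \ref{transition}. We identify the bundles of forms and the anticanonical bundle of $\Phi_j^*J$ with those of $J$ by projection. The Dolbeault operator of $\Phi_j^*J$ then becomes an operator $\db_j$ whose coefficients are $\delta(\ep)$-close to those of $\db$. We have
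$$\db_j^2=0,\qquad \db_j\kappa_j^*=\kappa_j^*\db_{j+1}.$$

Fix $l=n+2$, so that the Sobolev space $H^l(U)$ is an algebra contained in $C^1(\bar U)$. For each of the finitely many $m$ occurring in $\Gamma$, let $\mathcal H=H^l(U,K_X^{-m})$.

\begin{lem}\label{model}
There are operators $\Theta$ from $K_X^{-m}$-valued $(0,p)$-forms to $(0,p-1)$-forms, $p=1,2$, which are bounded from $H^k(U)$ to $H^{k+1}(U_1)$ and satisfy $\db\Theta+\Theta\db=1$ on $(0,1)$-forms. The operator
$$A=\sigma_{-1}^*(1-\Theta\db):\mathcal H\to\mathcal H$$
is compact. Its nonzero eigenvalues are the numbers $e^{-w/2}$ with $R_{(m,w)}\ne0$, and its generalized eigenspaces are the $R_{(m,w)}$.
\end{lem}

\begin{proof}
We have $K_X^{-m}=K_X\otimes K_X^{-m-1}$, and $K_X^{-1}$ is positive by (\ref{soliton}). By the $L^2$-estimate on weakly pseudoconvex K\"ahler manifolds \cite[Chapter VIII]{De}, the $\db$-Neumann Laplacian of $U$ has a bounded inverse $\mathsf G$ in positive degrees. Take $\Theta=\db^*\mathsf G$, and use interior elliptic regularity.

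The section $(1-\Theta\db)s$ is holomorphic on $U$, so $A$ is compact. A generalized eigenvector with nonzero eigenvalue lies in the image of $A$, so it is holomorphic. On holomorphic sections $A=\sigma_{-1}^*$. The Fourier components of such a section under $\T$ are homogeneous, and they extend to $X$ by the flow $\sigma_s$. This gives the last statement.
\end{proof}

For a chain and $j_0\le j<N$, define
$$A_j=\kappa_j^*(1-\Theta\db_{j+1}),\qquad S_j=\kappa_j^*(1-\db_{j+1}\Theta-\Theta\db_{j+1}).$$
Here $A_j$ acts on $\mathcal H$, and $S_j$ acts on $(0,1)$-forms of class $H^{l-1}(U)$. For all other $j\in\mathbb Z$, put $A_j=A$.

\begin{lem}\label{intertwine}
For $j_0\le j<N$,
$$\db_jA_j=S_j\db_{j+1},\qquad \|S_j\|\le\delta(\ep),\qquad\|A_j-A\|\le\delta(\ep).$$
\end{lem}

\begin{proof}
The identity follows from $\db_{j+1}^2=0$. With $b=\db-\db_{j+1}$, we have
$$S_j=\kappa_j^*(b\,\Theta+\Theta\, b),\qquad A_j-A=(\kappa_j^*-\sigma_{-1}^*)(1-\Theta\db)+\kappa_j^*\Theta\, b.$$
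The first order operator $b$ has small coefficients, and $\Theta$ recovers the derivative that $b$ loses. The operator $\kappa_j^*-\sigma_{-1}^*$ is small from $H^{l+1}(U_1)$ to $H^l(U)$, and $1-\Theta\db$ maps $\mathcal H$ boundedly into $H^{l+1}(U_1)$.
\end{proof}

Fix $\eta>0$ such that, for each $\gamma=(m,w)\in\Gamma$, the annulus $\mathcal A_\gamma=\{|\log|z|+w/2|\le\eta\}$ contains no eigenvalue of $A$ except $e^{-w/2}$. Let $\pi_\gamma$ be the spectral projection onto $R_\gamma$. The following is the main result of this section.

\begin{prop}\label{spectral}
For each chain there are projections $\pi_{j,\gamma}$ of $\mathcal H$, with images $E_{j,\gamma}$, such that:

(1) $\|\pi_{j,\gamma}-\pi_\gamma\|\le\delta(\ep)$ and $\pi_{j,\gamma}A_j=A_j\pi_{j+1,\gamma}$;

(2) $\|\db_js\|_{H^{l-1}}\le C2^{j-N}\|s\|$ for $s\in E_{j,\gamma}$ and $j_0\le j\le N$;

(3) if a sequence of chains and integers $b_k$ satisfy $A^{(k)}_{b_k+j}\to A'$ strongly for every fixed $j$, then $\pi^{(k)}_{b_k,\gamma}$ converges strongly to the spectral projection of $A'$ for $\mathcal A_\gamma$.
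\end{prop}

\begin{proof}
Define $\mathbf A$ on $\ell^2(\mathbb Z,\mathcal H)$ by $(\mathbf As)_j=A_js_{j+1}$. When all $A_j$ equal $A$, the Fourier transform turns $\mathbf A$ into multiplication by $e^{\ii\theta}A$. Then $\partial\mathcal A_\gamma$ lies in the resolvent set, and the spectral projection for $\mathcal A_\gamma$ is diagonal with entries $\pi_\gamma$. In general, Lemma \ref{intertwine} shows that the resolvent is still uniformly bounded on $\partial\mathcal A_\gamma$, and that the projection changes by $\delta(\ep)$.

Conjugation by the multiplier $(e^{\ii j\theta})_j$ replaces $\mathbf A$ by $e^{\ii\theta}\mathbf A$, and $\mathcal A_\gamma$ is rotation invariant. So the projection commutes with all these multipliers, and hence it is diagonal. Its entries $\pi_{j,\gamma}$ satisfy (1). In (3), the shifted operators $\mathbf A^{(k)}$ converge strongly, and so do their uniformly bounded resolvents. This proves (3).

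By (1), the map $\iota_j=\pi_{j,\gamma}|_{R_\gamma}$ is an isomorphism onto $E_{j,\gamma}$, and
\begin{align}\label{gj}
g_j=\iota_j^{-1}A_j\iota_{j+1}\quad\text{is $\delta(\ep)$-close to }e^{-w/2}{\rm Id}\text{ on }R_\gamma.
\end{align}
Thus each $s\in E_{j,\gamma}$ can be written as $A_j\cdots A_{N-1}s_N$ with $\|s_N\|\le C^{N-j}\|s\|$. Then $\db_js=S_j\cdots S_{N-1}\db_Ns_N$, and (2) holds as soon as $C\delta(\ep)\le\frac12$.
\end{proof}

\section{Luna's slice and a conservation law}

In this section, we regard the multiplication of sections as a point in a representation of $G=\prod_{\gamma\in\Gamma}{\rm GL}(R_\gamma)$. Let
$$\mathbb V=\bigoplus_{\gamma,\gamma',\gamma+\gamma'\in\Gamma}{\rm Hom}(R_\gamma\otimes R_{\gamma'},R_{\gamma+\gamma'}).$$
For $x\in\mathbb V$, let $I(x)\subset{\rm Sym}(E)$ be the ideal generated by the elements $e\cdot e'-x(e,e')$. Let $x_*\in\mathbb V$ be the multiplication of $R$. By the choice of $D$, we have $R={\rm Sym}(E)/I(x_*)$. So the stabilizer of $x_*$ is the automorphism group of the bigraded ring $R$. Its identity component $G_*$ is reductive by Theorem \ref{rigid}(1).

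Choose $G_*$-invariant splittings $\mathfrak g=\mathfrak g_*\oplus\mathfrak p$ and $\mathbb V=\mathfrak g\cdot x_*\oplus\mathcal N$. By the inverse function theorem, each $x$ near $x_*$ has a unique form
$$x=\exp(p)\cdot(x_*+v),\qquad p\in\mathfrak p,\quad v\in\mathcal N\quad\text{small}.$$
Let $P_1,\dots,P_q$ be nonconstant homogeneous generators of $\C[\mathcal N]^{G_*}$, and define
$$\Psi(x)=(P_1(v),\dots,P_q(v)).$$
This is a holomorphic map near $x_*$, and $\Psi(x_*)=0$.

\begin{lem}\label{slice}
(1) $\Psi(g\cdot x)=\Psi(x)$ for $x$ near $x_*$ and $g$ near the identity.

(2) Suppose that $v\in\mathcal N$ is small, $\Psi(x_*+v)=0$, and a compact connected group $\K_1\subset G$ fixes $x_*+v$. Then there is a one-parameter subgroup $\beta$ of $G_*$, commuting with $\K_1$, such that $\lim_{\tau\to0}\beta(\tau)v=0$.
\end{lem}

\begin{proof}
(1) Write $g\exp(p)=\exp(p')h$ with $p'\in\mathfrak p$ small and $h\in G_*$ near the identity. Then $g\cdot x=\exp(p')\cdot(x_*+hv)$.

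(2) Suppose that $a+p$ annihilates $x_*+v$, where $a\in\mathfrak g_*$ and $p\in\mathfrak p$. Then $p\cdot(x_*+v)=-a\cdot v\in\mathcal N$, and so $p=0$ by transversality. Hence $\K_1\subset G_*$. All invariants vanish at $v$, so $0\in\overline{G_*v}$. If $v\neq0$, then $\K_1$ lies in Kempf's optimal parabolic subgroup of $v$ \cite{Ke}. Being compact, it lies in a Levi factor, which is the centralizer of an optimal one-parameter subgroup $\beta$.
\end{proof}

For a chain, define $x_j\in\mathbb V$ by
$$x_j(e,e')=\iota_j^{-1}\pi_{j,\gamma+\gamma'}(\iota_je\cdot\iota_je'),\qquad e\in R_\gamma,\quad e'\in R_{\gamma'}.$$
Clearly $|x_j-x_*|\le\delta(\ep)$.

\begin{prop}\label{conserved}
If $j_0\le a\le b\le N$, then $|\Psi(x_a)-\Psi(x_b)|\le C2^{b-N}$, where $C$ is independent of the chain.
\end{prop}

\begin{proof}
Let $s=\iota_{j+1}e$ and $s'=\iota_{j+1}e'$, where $e,e'$ are unit vectors. The pullback $\kappa_j^*$ is multiplicative, and $\db_{j+1}$ is a derivation. By Proposition \ref{spectral}(2), $A_j$ agrees with $\kappa_j^*$ on $s$, $s'$ and $ss'$ up to an error $O(2^{j-N})$. Thus
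$$\|A_j(ss')-A_js\cdot A_js'\|\le C2^{j-N}.$$
Applying $\iota_j^{-1}\pi_{j,\gamma+\gamma'}$ and Proposition \ref{spectral}(1), we get
$$|g_j\cdot x_{j+1}-x_j|\le C2^{j-N}.$$
The element $(e^{-w/2}{\rm Id})_\gamma\in G$ acts trivially on $\mathbb V$. So $\Psi(g_j\cdot x_{j+1})=\Psi(x_{j+1})$ by (\ref{gj}) and Lemma \ref{slice}(1). Hence $|\Psi(x_{j+1})-\Psi(x_j)|\le C2^{j-N}$, and we sum over $j$.
\end{proof}

\section{Tangent flows near a smooth shrinker}

In this section, $X'$ is a tangent flow at infinity which satisfies (H) and has a $3\ep$-chart $\Phi'$. We identify the domain of $\Phi'$ with its image. Then $Z'$ is close to $Z$, so it points outward along $\partial U$. The charts $\sigma_j'\Phi'$ have the constant transition $\sigma'_{-1}$. The constructions above therefore give operators $A',S'$, spectral subspaces $E'_\gamma$ of $A'$, isomorphisms $\iota':R_\gamma\to E'_\gamma$ and a point $x'\in\mathbb V$. Put $E'=\bigoplus E'_\gamma$ and $X^\circ=\bigcup_s\sigma'_s(U)$.

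\begin{lem}\label{homog}
For $\gamma=(m,w)\in\Gamma$, the space $E'_\gamma$ is spanned by the homogeneous holomorphic sections of $K^{-m}$ on $X^\circ$ with weights $w'$ satisfying $|w'-w|\le2\eta$. In fact $|w'-w|\le\delta(\ep)$ for these weights, and $\iota'e\cdot\iota'e'=\iota'x'(e,e')$.
\end{lem}

\begin{proof}
We have $\db'A'=S'\db'$, where $S'$ is small and $A'$ has a bounded inverse on $E'_\gamma$. So the elements of $E'_\gamma$ are holomorphic. On holomorphic sections, $A'$ is the pullback by $\sigma'_{-1}$. Thus $E'_\gamma$ is the sum of the generalized eigenspaces of this pullback with eigenvalues in $\mathcal A_\gamma$. Its elements extend to $X^\circ$, and it is invariant under the Lie derivative $L_{Z'}$.

Let $B$ be the part of a fixed sublevel set of $f'$ which lies in the chart, with the level chosen so that $\bar U\subset B\subset X^\circ$. The flow of $\xi'$ acts isometrically on the compact set $B$. So $L_{Z'}=-\frac{\ii}2L_{\xi'}$ is Hermitian on $E'_\gamma$ for the product of $L^2(B)$, and it can be diagonalized. The estimate of the weights follows from (\ref{gj}). It implies that $E'_\gamma E'_{\gamma'}\subset E'_{\gamma+\gamma'}$.
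\end{proof}

By homogeneity, $\iota'e$ is close to $e$ on any fixed compact subset of $X$ once $\ep$ is small. We next approximate the functions in $E'$ by global ones.

\begin{lem}\label{global}
Let $h'\in E'_{(0,w)}$ be homogeneous of weight $w'$, with $\|h'\|\le1$. Then there is a holomorphic function $y$ of weight $w'$ on $\reg$, bounded on bounded sets, such that $|y-h'|\le\delta(\ep)$ on $\bar U$.
\end{lem}

\begin{proof}
Fix a cut-off function $\chi$ which is $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put $u=\chi(f'-L)h'$ in the chart and $u=0$ outside it. Then $\xi'u=\ii w'u$. For $h\in R_{(0,w)}$, the norm of $\db(\chi(f-L)h)$ in $L^2(\nu)$ tends to $0$ as $L\to\infty$, by (\ref{Zf}) and Lemma \ref{growth}(1) below. Hence, if $L=L(\ep)$ tends to infinity slowly enough, then $\|\db u\|\le\delta(\ep)$ in $L^2(\nu')$.

The function $v=(\xi'-\ii w')Q_su$ solves $\partial_sv=\Delta_{f'}v$ and vanishes at $s=0$. Also $|v|\le C(1+d)$. Since
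$$\frac d{ds}\|\zeta_kv\|^2\le C\int|\nabla\zeta_k|^2|v|^2d\nu',$$
(B3) gives $v=0$. It follows that $y_s=e^{w's/2}Q_su$ solves $\partial_sy_s=-\Box y_s$.

The forms $\alpha_s=\db y_s$ solve $\partial_s\alpha_s=-\Box\alpha_s$, and they are bounded on finite time intervals by (B4). Applying (\ref{BK}) to $\zeta_k\alpha_s$, we get
$$\frac d{ds}\|\zeta_k\alpha_s\|^2\le-2\|\zeta_k\alpha_s\|^2+C\int|\nabla\zeta_k|^2|\alpha_s|^2d\nu'.$$
Thus $\|\alpha_s\|\le e^{r-s}\|\alpha_r\|$ for $s\ge r$. Using the same cut-off functions, we also have
$$\frac d{ds}\|y_s-y_r\|^2=-2\,{\rm Re}\langle\alpha_s,\alpha_s-\alpha_r\rangle\le2\|\alpha_s\|\|\alpha_r\|.$$
Hence $\|y_s-y_r\|^2\le2\|\alpha_r\|^2$. So $y_s$ converges in $L^2$ to a holomorphic function $y$ of weight $w'$, with $\|y-u\|\le\delta(\ep)$. The mean value inequality gives the estimate on $\bar U$. Finally, $y_{s+1}=e^{w'/2}Q_1y_s$, so $y$ is bounded on bounded sets by (\ref{sup}).
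\end{proof}

\begin{lem}\label{smooth}
$X'$ is a smooth shrinker and $X'=X^\circ$.
\end{lem}

\begin{proof}
This is clear if $X$ is compact. Otherwise, choose a homogeneous basis of each $E'_{(0,w)}$ which is orthonormal in $L^2(B)$. Let $y_1,\dots,y_r$ be the corresponding functions from Lemma \ref{global}, and set $\varrho=\sum|y_i|^2$. The functions $h_i$ have no common zero on $\partial U$, and they all vanish over the vertex of $Y$. So there is $c_0>0$ such that $\varrho>c_0$ on $\partial U$ and $\varrho<c_0$ at some point of $U$.

For every $x\in\reg$, the function $\varrho(\sigma'_{-s}x)$ decreases to $0$ as $s\to\infty$. Once it is at most $c_0$, the trajectory cannot meet $\partial U$. So the trajectory either stays in $U$ or stays outside $\bar U$ from then on. These alternatives divide $\reg$ into two open sets, and the first is not empty. Since $\reg$ is connected, only the first alternative occurs. Thus $\reg=X^\circ$, and $\{\varrho\le c_0\}$ is a compact subset of $U$.

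Every sublevel set of $\varrho$ is carried into $\{\varrho\le c_0\}$ by some $\sigma'_{-s}$, so it is compact. As $\varrho$ is bounded on bounded sets, $\reg$ is complete.
\end{proof}

Now $E'$ is a subspace of $R'=R(X')$, and each $E'_\gamma$ is invariant under $\K'$.

\begin{lem}\label{finite}
$R'$ is finite and birational over the subring $B'$ generated by $E'$.
\end{lem}

\begin{proof}
The variety ${\rm Spec}\,R'$ is the disjoint union of $Y'$ and the total space $K_{X'}^\times$ of $K_{X'}$ without its zero section. Similarly $K_X^\times$ is an open subset of ${\rm Spec}\,R$. So the evaluation map $K_X^\times\to E^*$ is an injective immersion.

The sections in $E'$ with $m>0$ have no common zero on $\bar U$, since they are close to those in $E$. By homogeneity they have none on $X'$. The common zero set of the functions in $E'$ is $\sigma'_s$-invariant and misses $\partial U$. Every orbit meets $U$, so this set lies in $U$ and is compact. Its image in $Y'$ is finite and invariant, so it is the vertex. Thus $E'$ vanishes only at the vertex of ${\rm Spec}\,R'$, and $R'$ is finite over $B'$.

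Suppose that $v_1,v_2\in K^\times_{X'}$ have the same image in $(E')^*$. This property is preserved by $\sigma'_s$ and by scalar multiplication. So we may assume that $v_1,v_2$ lie over $\bar U_1$ and that $|v_1|=1$. The sections with $m>0$ then give $C^{-1}\le|v_2|\le C$. Near this compact set, the evaluation map of $E'$ is $C^1$-close to that of $E$. Hence $v_1=v_2$, and the extension is birational.
\end{proof}

\begin{prop}\label{gap}
If $\Psi(x')=0$, then $X'$ is isomorphic to $X$ as a shrinker.
\end{prop}

\begin{proof}
After changing $\iota'$ by an element of $G$, we may assume that $x'=x_*+v$ with $v\in\mathcal N$. The group $\K'$ acts on $E'\cong E$ and fixes $x'$. Let $\beta$ be given by Lemma \ref{slice}(2), and put $x_\tau=x_*+\beta(\tau)v$ for $\tau\in\C$. Let $\mathcal B$ be the quotient of ${\rm Sym}(E)[\tau]/I(x_\tau)$ by its $\tau$-torsion. It is bigraded, and its graded pieces are free $\C[\tau]$-modules of finite rank. The torus $\T$ acts on each $R_\gamma$ by a character. Hence $\C^*\times\T\times\K'$ acts on $\mathcal B$.

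The fibers of $\mathcal B$ over $\tau\ne0$ are isomorphic to $B_1={\rm Sym}(E)/I(x')$. By Lemma \ref{homog}, $B_1$ maps onto $B'$, so $\dim B_1\ge n+1$. The fiber over $0$ is a quotient of $R$ with the same Hilbert function as $B_1$. Since $R$ is a domain of dimension $n+1$, this fiber is $R$, and $\dim B_1=n+1$.

A large multiple of $\deg$ plus the $\C^*$-weight gives a positive grading of $\mathcal B$. Since $\mathcal B/\tau\mathcal B$ is a normal domain, so is $\mathcal B$, and therefore so is $B_1$. Comparing dimensions gives $B_1=B'$. Then Lemma \ref{finite} gives $B'=R'$.

Thus $\mathcal X={\rm Proj}\,\mathcal B$ is flat over $\C$, with smooth fibers $X$ and $X'$, and it is projective over an affine variety. The proposition follows from Theorem \ref{rigid}(2).
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{typeI}}

We first prove a more general statement.

\begin{theo}\label{general}
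Suppose that a noncollapsed ancient solution of (\ref{flow}) has a smooth tangent flow at infinity $X$, and that all its tangent flows at infinity satisfy (H). Then (\ref{rescale}) converges smoothly to $X$ as $\tau\to\infty$.
\end{theo}

\begin{proof}
By self-similarity of the limits, it suffices to consider $\tau=e^j$ with $j\in\mathbb Z$. Fix a small $\ep$. We claim that there is an $\ep$-chart at every large scale. As $\ep$ is arbitrary, the claim implies the theorem.

Suppose that the claim fails. Let $a_k\to\infty$ be scales along which the flow converges to $X$. Let $b_k$ be the largest integer such that every scale in $[a_k,b_k]$ has an $\ep$-chart. Then $b_k<\infty$ and $b_k-a_k\to\infty$. Passing to a subsequence, the flow converges along $b_k$ to a tangent flow $X'$. By (B2), the $\ep$-charts at the scales $b_k$ give a $2\ep$-chart $\Phi'$ in $X'$.

Let $F_k$ and $F'_k$ be the maps realizing the smooth convergence to $X$ and to $\reg$, respectively. Choose $\ell_k\to\infty$ slowly, and define
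$$\Phi_{a_k+j}=F_k\sigma_j,\qquad\Phi_{b_k+j}=F_k'\sigma'_j\Phi',\qquad|j|\le\ell_k.$$
These are $3\ep$-charts. At the scales between the two blocks, choose any $\ep$-charts. We apply Lemma \ref{transition} successively, moving downward from the second block. Since the isometries commute with $\sigma_j$, one isometry serves for the whole first block. We obtain a chain with $j_0=a_k-\ell_k$ and $N=b_k+\ell_k$.

On the two blocks the transitions are $\sigma_{-1}$ and $\sigma'_{-1}$, and the complex structures converge. So $A_{a_k+j}\to A$ and $A_{b_k+j}\to A'$ for each fixed $j$. By Proposition \ref{spectral}(3), we have $x_{a_k}\to x_*$ and $x_{b_k}\to x'$. Proposition \ref{conserved} gives
$$|\Psi(x_{b_k})-\Psi(x_{a_k})|\le C2^{-\ell_k}\to0.$$
Hence $\Psi(x')=0$, and $X'\cong X$ by Proposition \ref{gap}. But then the scale $b_k+1$ has an $\ep$-chart for large $k$. This contradicts the choice of $b_k$.
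\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (a), condition (H) holds since $|\nabla f'|$ grows at most linearly. In case (b), a diagonal argument shows that each tangent flow at infinity is a noncollapsed limit of compact KR flows. By Hallgren-Zhang \cite{HZ}, such a shrinker is a polarized Fano fibration with smooth locus $\reg$. Its soliton vector field generates a subgroup of an algebraic torus acting on $X'$, so (H) holds. In both cases Theorem \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{typeI}]
Under these assumptions the Nash entropy is bounded, and the tangent flows at infinity are the smooth asymptotic shrinkers of \cite{Na} (cf. \cite[Section 10]{CMZ2}). Thus Theorem \ref{main}(a) applies.
\end{proof}

\section{Appendix}

In this appendix, we prove Theorem \ref{rigid}. The method is the convexity argument of Berndtsson \cite{Bn} and Berman \cite{Be}, applied to limits of Bergman paths as in \cite{PS}.

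\subsection{Growth estimates and reductivity}
Let $dV=(2\pi)^{-n}\omega^n/n!$ and $\mu=e^{-f}dV$. We regard $\mu$ as a Hermitian metric $e^{-\varphi}$ on $K_X^{-1}$. Then
$$\ii\partial\db\varphi=\omega,\qquad\frac d{ds}\sigma_s^*\varphi=f\circ\sigma_s.$$
Put $F=f+n+1$ and $\rho=\sum|h_i|^{2/w_i}$, where $w_i$ is the weight of $h_i$. Thus $\rho$ is proper and $\sigma_s^*\rho=e^s\rho$. Estimates like the following can be found in \cite{LZ,EZ}.

\begin{lem}\label{growth}
(1) For $s\in R_{(m,w)}$, all powers of $F$ are integrable with respect to $|s|^2e^{-(m+1)\varphi}$.

(2) $C^{-1}(1+\rho)\le F\le C(1+\rho)$.

(3) If $\varphi'$ comes from a second shrinker on $X$ with the same $\xi$, then $\sigma_{-C}^*\varphi-C\le\varphi'\le\sigma_C^*\varphi+C$.
\end{lem}

\begin{proof}
The upper bound in (2) follows from (\ref{Zf}). The divergence of $Z$ with respect to the measure in (1) is $w-(m+1)f$, which tends to $-\infty$. So the masses of the shells $\{e^j\le\rho\le e^{j+1}\}$ decay faster than any exponential in $j$. This proves (1).

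The semigroup $P_t=e^{2t\Delta_f}$ satisfies $P_th_i=e^{-w_it}h_i$. By Wang's Harnack inequality \cite{Wa},
$$|P_th(x)|^2\le P_t|h|^2(x')\exp\Big(\frac{d(x,x')^2}{e^{2t}-1}\Big).$$
Average over $x'$ in a fixed ball and take $e^{2t}=2+d(x)^2$. We get $|h_i|^2\le C(1+d^2)^{w_i}\le CF^{w_i}$, which completes (2).

For large $C$, (2) shows that the derivative $f\circ\sigma_C-f'$ of $\sigma_C^*\varphi-\varphi'$ along $Z$ is nonnegative on $\{\rho\ge1\}$. So this function is bounded below. Exchanging $\varphi$ and $\varphi'$ gives the other half of (3).
\end{proof}

By (\ref{BK}), $\Box$ has no spectrum in $(0,1)$ on functions. If a real $\T$-invariant $\theta\in L^2$ satisfies $\Box\theta=\theta$, then (\ref{BK}) shows that $V=\frac12\nabla\theta$ is real holomorphic. So $JV$ lies in the Lie algebra $\mathfrak k$ of $\K$. The flow $\beta_t$ of $V$ satisfies $\frac d{dt}\beta_t^*\varphi=\theta\circ\beta_t$. We call $\theta$ the \emph{potential} of $V$.

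\begin{proof}[Proof of Theorem \ref{rigid}(1)]
The Lie algebra of the group is $\mathfrak a\oplus\C$. Here $\C$ acts through the degree $m$, and $\mathfrak a$ consists of complete $\T$-invariant holomorphic vector fields on $X$. Let $\beta_z$, $z\in\C$, be the flow of an element of $\mathfrak a$. Put $\psi_z=\beta_z^*\varphi-\varphi$ and $\theta=\partial_z\psi_z|_{z=0}$. Then $\theta$ is a $\T$-invariant complex potential of this field, and $\Box\theta=\theta$.

We claim that $\theta\in L^2$. For $|z|\le1$, the functions $\rho\circ\beta_z$ and $\rho$ are uniformly comparable. So Lemma \ref{growth}(3) holds uniformly for $\beta_z^*\varphi$, and $|\psi_z|\le CF$. Since $\psi_z(x)$ is subharmonic in $z$,
$$\int_{|z|\le1/2}|\theta(\beta_zx)|^2=\int_{|z|\le1/2}|\partial_z\psi_z(x)|^2\le CF(x)^2.$$
On the other hand,
$$\int|\theta|^2\mu=\int|\theta\circ\beta_z|^2\beta_z^*\mu\le C\int|\theta\circ\beta_z|^2\sigma_{-C}^*\mu.$$
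Averaging over $z$ proves the claim.

The operator $\Box$ is real on $\T$-invariant functions. So ${\rm Re}\,\theta$ and ${\rm Im}\,\theta$ are potentials, and $\mathfrak a=\mathfrak k\oplus J\mathfrak k$. Thus the identity component of the group is the complexification of a compact group.
\end{proof}

In particular, every compact connected group of algebraic automorphisms commuting with $\T$ is conjugate into $\K$.

\subsection{Limits of Bergman paths}
For each $m$, let $\{s_i\}$ be a basis of $\bigoplus_wR_{(m,w)}$ consisting of homogeneous sections of weights $w_i$, which is orthonormal for $\int|s|^2e^{-(m+1)\varphi}$. Put $a_i=w_i/(m+1)$. Let $\lambda_i$ be real numbers with $|\lambda_i|\le C_0(w_i+cm)$, and define
$$\varphi_t^m=\frac1m\log\sum_ie^{t\lambda_i}|s_i|^2,\qquad v_m=\partial_t\varphi^m_t|_{t=0}.$$
A path is called \emph{psh} if it is plurisubharmonic in $(x,z)$, where $t=z+\bar z$.

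\begin{lem}\label{path}
Along a subsequence of $m=k!$, the paths $\varphi_t^m$ converge in $L^1_{\rm loc}$ to a $\T$-invariant psh path $\varphi_t$, and $v_m$ converges weakly to a function $v$. Moreover:

(1) $|\varphi_t-\varphi|\le C|t|F$ for $|t|\le1$, and $\varphi_t\ge\varphi+tv$ almost everywhere;

(2) $\int\chi(f)v\,dV=\lim m^{-n-1}\sum_i\lambda_i\chi(a_i)$ for every $\chi\in C_c(\mathbb R)$;

(3) $L(t)=-\log\int e^{-\varphi_t}$ is finite and convex, and $\int v\,d\nu$ is a subgradient of $L$ at $0$.
\end{lem}

\begin{proof}
Let $\mu_i=|s_i|^2e^{-(m+1)\varphi}$. By the Bergman kernel expansion on complete manifolds \cite[Theorem 6.1.1]{MM}, $m^{-n}\sum\mu_i\to dV$ locally uniformly. In particular $\varphi_0^m\to\varphi$. The bound on $\lambda_i$ gives
\begin{align}\label{squeeze}
\sigma^*_{-C_0|t|}\varphi_0^m-C|t|\le\varphi_t^m\le\sigma_{C_0|t|}^*\varphi^m_0+C|t|.
\end{align}
Together with convexity in $t$ and (\ref{Zf}), this gives the convergence and (1).

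Integrating by parts along $Z$, we find
$$\int f\,d\mu_i=a_i,\qquad(m+1)\int(f-a_i)^2d\mu_i=\int Z(f)\,d\mu_i\le a_i+n.$$
Fix a large number $b$. The indices with $a_i\le b$ number $O(m^n)$, and for them $\int\chi(f)d\mu_i-\chi(a_i)\to0$ uniformly. For the other indices, $|\lambda_i|\le Ce^{w_i}e^{-mb/2}$. Also
$$\sum e^{w_i}|s_i|^2=\sigma_1^*\sum|s_i|^2\le e^{C_1m}e^{m\varphi}$$
on the support of $\chi(f)$. So these indices contribute nothing in the limit if $b>2C_1$. Since $v_m\sum\mu_i=m^{-1}\sum\lambda_i\mu_i$, we obtain (2).

By (\ref{squeeze}), $L$ is finite. Let $\Delta$ be a disc centered at $z_0$. Apply the optimal $L^2$ extension theorem \cite{GZ} on the product of $\Delta$ with an affine open subset of $X$. It extends the function $1$ on the fiber over $z_0$ to a holomorphic function $H$, such that the mean over $\Delta$ of $\int|H|^2e^{-\varphi_t}$ is at most $e^{-L(t_0)}$. The function $H$ extends to $X\times\Delta$, because $\varphi_t$ is locally bounded. After averaging over $\T$, it depends only on $z$. By Jensen's inequality, the mean of $L$ over $\Delta$ is at least $L(t_0)$. So $L$ is convex. Finally $L(t)\ge-\log\int e^{-tv}\mu$ near $t=0$, with equality at $0$. This proves (3).
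\end{proof}

The choice $\lambda_i=m$ in (2) shows that $m^{-n}\sum\delta_{a_i}\to f_*dV$. We also need the following special case. Suppose that $\beta_t^*s_i=e^{t\lambda_i/2}s_i$, where $\beta_t$ is the flow of a field with potential $\theta$. Then $\varphi_t=\beta_t^*\varphi$ and $L$ is constant. Hence
\begin{align}\label{product}
v=\theta,\qquad\int v\,d\nu=0.
\end{align}

\begin{lem}\label{equality}
Suppose that $\varphi_t$ is $\K$-invariant and that $L$ is affine on $[0,t_1]$. Then $\varphi_t=\beta_t^*\varphi+L(t)-L(0)$ on $[0,t_1]$, where $\beta_t$ is the flow of a field $V$ with $JV$ in the center of $\mathfrak k$.
\end{lem}

\begin{proof}
We may assume that $L$ is constant. Put $\psi_t=\varphi_t-\varphi$ and $u=\lim_{t\downarrow0}\psi_t/t$, so that $\psi_t\ge tu$. Since $\int e^{-\psi_t}d\nu=1$, Lemma \ref{path}(1) and dominated convergence give
$$\int\psi_t\,d\nu=\int(e^{-\psi_t}-1+\psi_t)\,d\nu=\frac{t^2}2\int u^2d\nu+o(t^2).$$
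In particular $\int u\,d\nu=0$. Let $W$ be a compactly supported smooth $(1,0)$-field. Plurisubharmonicity gives, in the sense of distributions,
$$\ddot\psi_t\ge2\,{\rm Re}\,W(\dot\psi_t)-\partial\db\varphi_t(W,\bar W).$$
Test this against $\chi\nu$, where $0\le\chi\le1$ is a cut-off function equal to $1$ near the support of $W$. Integrate twice in $t$ and let $t\to0$. We obtain
$$\int u^2d\nu\ge2\,{\rm Re}\langle Wu,\nu\rangle-\int|W|^2d\nu.$$
Thus $u\in W^{1,2}$ and $\|\db u\|\le\|u\|$.

Being $\T$-invariant with mean zero, $u$ is orthogonal to the holomorphic functions. The spectral gap then forces $\Box u=u$. So $u$ is the potential of a field $V$, and $JV$ is central because $u$ is $\K$-invariant. Since $\varphi_t$ is invariant under $JV$, the path $\beta_{-t}^*\varphi_t$ is psh, and hence convex in $t$. It starts at $\varphi$ with nonnegative velocity, because $\psi_t\ge tu$. So $\beta_{-t}^*\varphi_t\ge\varphi$. The two volume forms have the same integral, so they are equal.
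\end{proof}

\subsection{Proof of Theorem \ref{rigid}(2)}
On $X'$, the torus $\T$ commutes with the maximal compact group $\K'$, so it acts through $\K'$. After changing the metric of $X$ by an automorphism commuting with $\T$, we may assume that $S^1\times\K'$ acts on $X$ through $\K$.

For $s\in R'$, let $\bar s$ be its $\C^*$-invariant extension over $\{\tau\ne0\}$ as a section of $K^{-m}_{\mathcal X/\C}$. Let $\lambda(s)$ be the order of $\bar s$ along $X$. The bundle $-K_{\mathcal X}$ is ample over the affine base, so $H^1(\mathcal X,K_{\mathcal X}^{-m})=0$ by Kawamata-Viehweg vanishing. Hence restriction to $X$ identifies the graded ring of the filtration $\lambda$ with $R$.

Choose orthonormal bases $\{s_i\}$ on $X'$ which are compatible with the filtration and consist of eigenvectors of a maximal torus of $\K'$. Let $\lambda_i=\lambda(s_i)$, and let $w_i,w_i'$ be the weights of $s_i$ for $\xi,\xi'$. Then $X$ has orthonormal eigenbases with the same weights, where the $\lambda_i$ are now the weights of the $\C^*$-action. By finite generation, all these weights satisfy the linear bound of Lemma \ref{path} on both $X$ and $X'$.

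\smallskip
\emph{Step 1: $\xi=\xi'$.} Let $\mathfrak m$ be a subsequential limit of $m^{-n}\sum\delta_{(a_i,a_i')}$. Apply Lemma \ref{path}(2) and (\ref{product}) to the numbers $w_i-w_i'$, on $X$ and on $X'$. The linear bounds allow us to take $\chi(a)=e^{-a}$ by dominated convergence. We get
$$\int(a-a')e^{-a}\,d\mathfrak m=0=\int(a-a')e^{-a'}d\mathfrak m.$$
Subtracting shows that $a=a'$ almost everywhere. So the function $v$ associated to the numbers $|w_i-w'_i|$ vanishes. It dominates the absolute value of the potential of $Z-Z'$. Hence $\xi=\xi'$ and $w_i=w_i'$.

\smallskip
\emph{Step 2: $R'\cong R$.} Let $\varphi_t$ be the $\K'$-invariant path on $X'$ given by the $\lambda_i$. By Lemma \ref{path}(2), and by (\ref{product}) on $X$, we have $\int v\,d\nu'=0$. So $L$ is nondecreasing on $[0,\infty)$.

Choose a coordinate polydisc $\{|z|\le r,\,|\tau|\le r\}$ in $\mathcal X$ centered at a point of $X$. On it, the function $\frac1m\log\sum|\tau^{-\lambda_i}\bar s_i|^2$ is plurisubharmonic, and it represents $\varphi^m_t$ for $t=-\log|\tau|^2$. It is bounded above on $\{|\tau|=r\}$ uniformly in $m$, and hence on the whole polydisc. So $L$ is bounded above on $[0,\infty)$, and therefore constant. By Lemma \ref{equality}, $\varphi_t=\beta_t^*\varphi'$ for $t\ge0$.

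Write $\beta_t^*s_i=e^{t\theta_i/2}s_i$. Fix $s=s_i$ of degree $m\ge1$, and let $\mathsf M=\sup|s|^2e^{-m\varphi'}$. This is finite, since $|s|^2e^{-m\varphi'}$ decreases along $Z'$ outside a compact set. The section $s^k$ has order $k\lambda_i$, and its squared norm is at most $C\mathsf M^k$. Expanding $s^k$ in the basis and letting $k\to\infty$, we get
$$e^{t\lambda_i}|s|^2\le\mathsf Me^{m\varphi_t},\qquad t\ge0.$$
Pulling back by $\beta_{-t}$ and taking the supremum gives $\lambda_i\le\theta_i$.

On $X$, the numbers $\theta_i-\lambda_i\ge0$ are the weights of a vector field with a potential. By (\ref{product}), this potential is nonnegative and has mean zero. So the field vanishes, and $\lambda_i=\theta_i$ in every degree. The filtration is thus split by a grading of $R'$, and $R'\cong R$ as bigraded rings.

\smallskip
\emph{Step 3: the metrics agree.} We can now regard $\varphi$ and $\varphi'$ as two shrinkers on $X$ with the same $\xi$. After applying an automorphism, $\K=\K'$. Choose homogeneous bases $\{s_i\}$ which are orthonormal for $\varphi$, such that $\{e^{\lambda_i/2}s_i\}$ is orthonormal for $\varphi'$. By Lemma \ref{growth}(3), these $\lambda_i$ satisfy the linear bound. The resulting path is $\K$-invariant and joins $\varphi_0=\varphi$ to $\varphi_1=\varphi'$.

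Apply Lemma \ref{path} at both ends. The numbers $(a_i,\lambda_i)$ are the same at the two ends, so $L$ has a common subgradient at $0$ and $1$. Thus $L$ is affine on $[0,1]$. By Lemma \ref{equality}, $\varphi'=\beta_1^*\varphi+{\rm const}$. Hence $\omega'=\beta_1^*\omega$ and $f'=\beta_1^*f$. \qed

\end{document}
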